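\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks, citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\numberwithin{equation}{section}

\begin{document}

\title[Non-smoothable cycles in every codimension]{Congruences for Chern numbers and non-smoothable cycles in every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{14C25, 57R20, 57R77, 14K12.}
\keywords{algebraic cycle, the Borel--Haefliger question, Chern number, Segre number, the Hattori--Stong relations, Jacobian}

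\begin{abstract}
Borel and Haefliger asked whether the class of a subvariety of dimension $d$ and codimension $k$ in a complex projective manifold is an integral combination of classes of smooth subvarieties. Koll\'ar and Voisin proved that this is so when $d<k$. We show that the answer is negative whenever $2\leq k\leq d$ and one of $k+1,\ldots,d+1$ has at least three nonzero binary digits. This includes all $k\geq3$ and $d\geq k+3$, whereas the earlier counterexamples missed infinitely many codimensions, starting with three. As a consequence the question is completely answered for cycles of almost every dimension $d$. We also determine the subgroup generated by smooth subvarieties of small codimension in a very general Jacobian. The proofs rest on $p$-adic valuations of explicit characteristic numbers.
\end{abstract}

\maketitle

\section{Introduction}\label{introduction}
Let $X$ be a smooth connected complex projective variety of dimension $n=k+d$, where $k\geq1$ and $d\geq0$. Denote by
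$$H^{2k}_{\rm sm}(X)\subset H^{2k}_{\rm alg}(X)\subset H^{2k}(X;\Z)$$
the subgroups generated by the classes of smooth, respectively arbitrary, closed subvarieties of dimension $d$. We call the pair $(k,d)$ \emph{smoothable} if these two subgroups coincide for every such $X$. The following question goes back to 1961 (\cite[5.17]{BH}).

\begin{question}[Borel--Haefliger]\label{question}
Which pairs $(k,d)$ are smoothable?
\end{question}

By Bertini's theorem all pairs $(1,d)$ are smoothable. Hironaka treated the case $d<k$, $d\leq3$ (\cite{Hir}), and Kleiman showed that $(k-1)!$ annihilates $H^{2k}_{\rm alg}/H^{2k}_{\rm sm}$ when $d\leq k+1$ (\cite{Kl}). The restriction $d\leq3$ was removed by Koll\'ar and Voisin (\cite{KV}; see \cite{Hu} for an extension to algebraic cobordism). These results, which even hold in the Chow groups, give

\begin{theorem}[Kleiman, Koll\'ar--Voisin]\label{positive}
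The pairs $(2,2)$, $(2,3)$ and all pairs $(k,d)$ with $d<k$ are smoothable.
\end{theorem}

The first counterexample, for $(k,d)=(2,7)$, was found on a Grassmannian by Hartshorne, Rees and Thomas (\cite{HRT}). Debarre found further ones of codimension two on Jacobians (\cite{De}). The strongest negative results known to us are those of \cite{BD} and \cite{BV}, the latter building on Benoist's examples over the real numbers (\cite{Be}). Write $wt(i)$ for the number of nonzero binary digits of $i$.

\begin{theorem}[Benoist--Debarre, Benoist--Voisin]\label{negative}
The pair $(k,d)$ is not smoothable in each of the following cases:
\begin{enumerate}
\item $wt\big(k+wt(k)\big)>wt(k)$ and $d\geq3k-2$;
\item $wt(k+1)\geq3$ and $d\geq k$.
\end{enumerate}
\end{theorem}

Both parts place an arithmetic condition on the \emph{codimension}. When $wt(k+1)\leq2$, Theorem \ref{negative} says nothing in the range $k\leq d<3k-2$. When in addition $k\equiv3\pmod4$, that is, for $k=3,7,11,15,19,23,31,\ldots$, it says nothing for any $d$. The purpose of this article is to remove the condition on the codimension.

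A smooth subvariety differs from a singular one in that its self-intersection is a Chern class, and Chern classes obey congruences. If $E$ is a complex vector bundle over a closed stably almost-complex manifold $M$, then by Atiyah and Hirzebruch (\cite{AH})
\begin{equation}\label{integrality}
\int_M ch(E)\,td(M)\in\Z,
\end{equation}
and by the Hattori--Stong theorem (\cite{Ha},\cite{St1}) every congruence among the Chern numbers of $M$ follows from (\ref{integrality}). Li and Lin (\cite{LL}) expressed the coefficients in these relations and in the signature formula through power sums, and read off $2$-adic valuations from the function $wt$. In this way they forced a self-intersection number to be divisible by $4$ and a signature to be even, which excludes stably almost-complex rational projective planes of real dimension larger than four. Similar valuations appear in our approach to Question \ref{question}, with the top Segre number in place of the signature.

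\emph{The first main result} (Theorem \ref{first}) is a congruence modulo $4$ for self-intersections of submanifolds whose dimension is at least half that of the ambient manifold. Its arithmetic hypothesis concerns the dimension of the submanifold instead of its codimension. \emph{The second main result} (Theorem \ref{second}) applies it to explicit $(\PP^1)^{2k}$-bundles and produces counterexamples in every codimension $k\geq2$. It follows that the bound of Koll\'ar and Voisin is optimal up to an additive error of at most three in all these codimensions, and that Question \ref{question} is answered outside three sparse families of pairs (Corollary \ref{corollary}). \emph{The third main result} (Theorem \ref{third}) uses (\ref{integrality}) at all primes to show that $H^{2k}_{\rm alg}/H^{2k}_{\rm sm}$ is cyclic of order $k!$ on a very general Jacobian of large dimension.

Section \ref{main results} fixes the notation and states these results. Section \ref{preliminaries} contains two arithmetic lemmas, on Segre numbers and on power sums. The three theorems are proved in turn in Sections \ref{proof first}, \ref{proof second} and \ref{proof third}. The pairs that we leave undecided are discussed in Section \ref{remarks}.

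\section{Main results}\label{main results}
\subsection{Background notation}
For a prime $p$ let $\nu_p$ be the $p$-adic valuation, normalized by $\nu_p(p)=1$. For a closed stably almost-complex manifold $V$ put
$$s(V):=c(V)^{-1},\qquad s[V]:=\int_Vs(V).$$
These are the total \emph{Segre class} and the \emph{top Segre number} of $V$.

Let $X$ be a compact complex manifold. A \emph{$U$-immersion of codimension $k$} is a $C^\infty$ immersion $f:V\to X$ of a closed manifold, together with a structure of complex vector bundle of rank $k$ on its normal bundle $N_f$. Then $V$ is stably almost-complex, with
\begin{equation}\label{normal}
c(N_f)=f^*c(X)\cdot s(V).
\end{equation}
We denote by $[f]\in H^{2k}(X;\Z)$ the Poincar\'e dual of $f_*[V]$. If $f$ is an embedding, we call $V$ a \emph{$U$-submanifold}; in that case $f^*[f]=c_k(N_f)$. Smooth subvarieties are $U$-submanifolds.

\subsection{Main results}
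We begin with the obstruction.

\begin{theorem}\label{first}
Let $k\geq1$ and $j\geq0$ satisfy $wt(k+j+1)\geq3$. Let $X$ be a compact complex manifold of dimension $2k+j$ carrying a class
$$a=a_0+a_1+\cdots+a_j,\qquad a_0=1,\quad a_i\in H^{2i}(X;\Z),$$
such that
\begin{equation}\label{hypothesis}
c(X)\cdot a\equiv1\pmod2.
\end{equation}
Let $\Gamma\subset H^{2k}(X;\Z)$ be a subgroup such that $\int_Xxx'a_j$ is even for all $x,x'\in\Gamma$. Then there is a homomorphism $\phi:\Gamma\to\Z/2$ with the following property. For every $U$-immersion $f:V\to X$ of codimension $k$ with $[f]\in\Gamma$,
\begin{equation}\label{congruence}
\int_X[f]^2a_j-\int_Vc_k(N_f)\,f^*a_j\equiv2\phi\big([f]\big)\pmod4.
\end{equation}
In particular $\phi$ vanishes on every element of $\Gamma$ which is the class of a $U$-submanifold.
\end{theorem}

\begin{remark}
For $j=0$ this is the kind of double point obstruction that underlies \cite{Be} and \cite{BV}. The new ingredient is the class $a$. If $a=c(W)$ for a bundle $W$ of rank $j$, then $\int_X[f]^2a_j$ is the self-intersection number of $V$ in the total space of $W$, where $V$ has exactly half the dimension.
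\end{remark}

Our answer to Question \ref{question} is

\begin{theorem}\label{second}
Let $2\leq k\leq d$, and assume that $wt(e+1)\geq3$ for some integer $e$ with $k\leq e\leq d$. Then there exist a smooth connected complex projective variety $X$ of dimension $k+d$ and a class $z\in H^{2k}_{\rm alg}(X)$ such that no odd multiple of $z$ lies in $H^{2k}_{\rm sm}(X)$.

If $d>k$, they can be chosen so that no odd multiple of $z$ is an integral combination of classes of $U$-submanifolds.
\end{theorem}

The first assertion for $e=k$ is Theorem \ref{negative}(2). Note also that the Chow group $CH_d(X)$ of such an $X$ is not generated by smooth subvarieties.

\begin{example}
Take $d=e=6$. For $k=3$ our variety is a $(\PP^1)^6$-bundle over an abelian threefold blown up at a point. To our knowledge this is the first counterexample in codimension three. For $k=5$ it is a $(\PP^1)^{10}$-bundle over an elliptic curve, while Theorem \ref{negative} requires $d\geq13$ in this codimension.
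\end{example}

\begin{corollary}\label{corollary}
\begin{enumerate}
\item A pair $(k,d)$ with $2\leq k\leq d$ is not smoothable, except possibly when
\begin{equation}\label{exceptions}
\begin{cases}
d=k&\text{and $wt(k+1)\leq2$, or}\\
d=k+1&\text{and $k$ or $k+1$ is a power of $2$, or}\\
d=k+2&\text{and $k+1$ is a power of $2$.}
\end{cases}
\end{equation}
\item If $wt(d+1)\geq3$, then $(k,d)$ is smoothable if and only if $k=1$ or $k>d$.
\item The same equivalence holds if $n=k+d$ satisfies $wt(n+2)\geq3$ and $n-1$ is not a power of $2$.
\end{enumerate}
\end{corollary}

The hypotheses in (2) and (3) exclude only $O(\log^2N)$ integers up to $N$.

The obstruction $\phi$ only involves the prime $2$. When $d$ is somewhat larger, every prime $p\leq k$ gives an obstruction, and on Jacobians the quotient $H^{2k}_{\rm alg}/H^{2k}_{\rm sm}$ can be computed exactly.

\begin{theorem}\label{third}
Let $k\geq2$, and let $(A,\theta)$ be the principally polarized Jacobian of a very general curve of genus $n\geq2k\big(2+\lfloor\log_2k\rfloor\big)$. Then
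$$H^{2k}_{\rm sm}(A)=\Z\cdot\theta^k\qquad\text{and}\qquad H^{2k}_{\rm alg}(A)/H^{2k}_{\rm sm}(A)\cong\Z/k!.$$
\end{theorem}

\begin{remark}
For $k=2$ this is known, with a better bound on $n$ (\cite{De},\cite{BD}). Theorem \ref{negative}(1) is proved in \cite{BD} by showing that this quotient has even order for the pairs in question. We take from these two papers the use of a Barth--Lefschetz theorem to control the normal bundle.
\end{remark}

\section{Preliminaries}\label{preliminaries}
\subsection{The top Segre number}
The following congruence is due to Rees and Thomas (\cite{RT}). We include a proof by explicit valuations, which also shows when it fails.

\begin{lemma}[Rees--Thomas]\label{segre}
Let $V$ be a closed stably almost-complex manifold of real dimension $2e$. If $wt(e+1)\geq3$, then $s[V]$ is divisible by $4$.
\end{lemma}

\begin{proof}
The map $V\mapsto s[V]$ is the complex genus of the series $1/(1+x)$, so it is a ring homomorphism on the complex cobordism ring. By Milnor's theorem (\cite[Ch. VII]{St2}) this ring is generated by the $\PP^i$ $(i\geq1)$ and by the smooth hypersurfaces $H_{i,l}\subset\PP^i\times\PP^l$ of bidegree $(1,1)$ $(i,l\geq2)$.

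Write $\langle x^i\rangle$ for the coefficient of $x^i$. Then
$$\sigma_i:=s[\PP^i]=\langle x^i\rangle(1+x)^{-i-1}=(-1)^i\binom{2i}{i},$$
and Legendre's formula $\nu_2(i!)=i-wt(i)$ gives
\begin{equation}\label{valuation}
\nu_2(\sigma_i)=wt(i).
\end{equation}
We have $\langle x^{i-1}\rangle(1+x)^{-i-1}=-\sigma_i/2$ and $(x+y)(1+x+y)=x(1+x)+y(1+y)+2xy$. Hence
\begin{equation}\label{hypersurface}
s[H_{i,l}]=\langle x^iy^l\rangle\frac{(x+y)(1+x+y)}{(1+x)^{i+1}(1+y)^{l+1}}
=\sigma_{i-1}\sigma_l+\sigma_i\sigma_{l-1}+\frac{\sigma_i\sigma_l}{2}.
\end{equation}
By (\ref{valuation}) the first two terms are divisible by $4$, and the third has valuation $wt(i)+wt(l)-1\geq1$. So $s$ is even on every generator, and divisible by $4$ on every product of two or more generators.

It remains to consider the generators of complex dimension $e$. For $\PP^e$ we have $wt(e)\geq wt(e+1)-1\geq2$. For $H_{i,l}$ we have $i+l=e+1$, so $wt(i)+wt(l)-1\geq wt(e+1)-1\geq2$.
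\end{proof}

\subsection{Power sums}
For $\rho=(\rho_1,\ldots,\rho_k)$ let $e_i(\rho)$ be the $i$-th elementary symmetric function and $p_l(\rho):=\sum_i\rho_i^l$ the $l$-th power sum. The relations (\ref{integrality}) control power sums, whereas the class of a submanifold is given by $e_k$. The formula for $e_k$ in terms of $p_1,\ldots,p_k$ has denominator $k!$. The next lemma removes this denominator by using more power sums.

\begin{lemma}\label{power sums}
Let $\rho_1,\ldots,\rho_k$ be algebraic numbers such that $p_l(\rho)\in\Z$ for $1\leq l\leq k+k\lfloor\log_2k\rfloor$. Then $e_i(\rho)\in\Z$ for all $i$.
\end{lemma}

\begin{proof}
The $e_i(\rho)$ are rational by Newton's identities. Fix a prime $p$, extend $\nu_p$ to $\overline{\Q}$, and let $\mathcal{R}$ be the valuation ring. It is enough to show that every $\rho_i$ lies in $\mathcal{R}$.

Suppose not. After renumbering there are $\mu>0$ and $1\leq r\leq k$ with $\nu_p(\rho_i)=-\mu$ for $i\leq r$ and $\nu_p(\rho_i)>-\mu$ for $i>r$. Then $\nu_p\big(e_r(\rho)\big)=-r\mu$. This is an integer, so $\mu\geq1/k$.

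The numbers $\tau_i:=\rho_i/\rho_1$ are units of $\mathcal{R}$ for $i\leq r$ and lie in its maximal ideal for $i>r$. Put $m:=k\lfloor\log_2k\rfloor+1$ and
$$P(t):=\prod_{i\leq r}(t-\tau_i),\qquad B(t):=t^m\prod_{i>r}(t-\tau_i).$$
Multiplication by $B$ on the free module $\mathcal{R}[t]/(P)$ has determinant $\prod_{i\leq r}B(\tau_i)$, which is a unit. So there is $C\in\mathcal{R}[t]$ of degree less than $r$ with $BC\equiv1\pmod P$. The polynomial
$$B(t)C(t)=\sum_{l=m}^{m+k-1}\lambda_lt^l\qquad(\lambda_l\in\mathcal{R})$$
takes the value $1$ at $\tau_i$ for $i\leq r$, and the value $0$ for $i>r$. Summing over $i$ gives
$$r=\sum_{l=m}^{m+k-1}\lambda_l\,\rho_1^{-l}\,p_l(\rho).$$
All power sums occurring here are integers. Thus $\nu_p(r)\geq m\mu>\lfloor\log_2k\rfloor$, which is impossible for $1\leq r\leq k$.
\end{proof}

\section{Proof of Theorem \ref{first}}\label{proof first}
Put $e:=k+j$. By (\ref{hypothesis}) we can write $c(X)a=1+2u$ with $u\in H^*(X;\Z)$. The total Steenrod square $Sq$ is an automorphism of $H^*(X;\Z/2)$, so there is $\omega\in H^*(X;\Z/2)$ such that $Sq(\omega)$ is the reduction of $u$. Define
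\begin{equation}\label{phi}
\phi(x):=\frac12\int_Xx^2a_j+\int_X\omega x\ \in\Z/2\qquad(x\in\Gamma).
\end{equation}
The hypothesis on $\Gamma$ shows that the first term is an integer. It also shows that $\phi$ is additive, because $\phi(x+x')-\phi(x)-\phi(x')$ is the parity of $\int_Xxx'a_j$.

Now let $f:V\to X$ be a $U$-immersion of codimension $k$ with $[f]\in\Gamma$. The manifold $V$ has real dimension $2e$. Since $c(N_f)$ ends in degree $2k$ and $a$ ends in degree $2j$, the component of degree $2e$ of $c(N_f)f^*a$ is $c_k(N_f)f^*a_j$. Therefore, by (\ref{normal}),
\begin{equation}\label{expansion}
\int_Vc_k(N_f)f^*a_j=\int_Vf^*\big(c(X)a\big)\,s(V)=s[V]+2\int_Vf^*u\cdot s(V).
\end{equation}

Let $v$ be the total Wu class of $V$. Thus $\int_VSq(y)=\int_Vvy$ for all $y\in H^*(V;\Z/2)$, and $Sq(v)$ is the total Stiefel--Whitney class of $V$, which is the reduction of $c(V)$ (\cite[\S11, \S14]{MS}). So, modulo $2$,
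\begin{equation}\label{wu}
\int_Vf^*u\cdot s(V)=\int_VSq\big(f^*\omega\cdot v^{-1}\big)=\int_Vf^*\omega=\int_X\omega\,[f].
\end{equation}
By Lemma \ref{segre} the term $s[V]$ in (\ref{expansion}) is divisible by $4$. Hence
$$\int_Vc_k(N_f)f^*a_j\equiv2\int_X\omega\,[f]\pmod4,$$
and comparison with (\ref{phi}) gives (\ref{congruence}).

If $f$ is an embedding, then $f^*[f]=c_k(N_f)$ and the left-hand side of (\ref{congruence}) is zero. This proves the last assertion. \qed

\section{Proof of Theorem \ref{second}}\label{proof second}
We need varieties on which (\ref{hypothesis}) holds, the pairing $\int_Xxx'a_j$ is even, and $\phi$ is nevertheless nonzero on an algebraic class. They will be fibre bundles. Monodromy makes the pairing even, and a twist by a line bundle makes $a_j$ an odd multiple of the class of a fibre.

\begin{proposition}\label{construction}
Let $k\geq2$ and $1\leq j\leq4$. There exist smooth connected projective varieties $T$, $X$, $V$ of dimensions $j$, $2k+j$, $k+j$, a holomorphic fibre bundle $p:X\to T$ with fibre $(\PP^1)^{2k}$, and a holomorphic immersion $f:V\to X$ with the following properties, where $F$ denotes any fibre of $p$.
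\begin{enumerate}
\item There is a class $a=1+a_1+\cdots+a_j$ satisfying (\ref{hypothesis}) such that $a_j=\delta[F]$ for an odd integer $\delta$.
\item $\int_Fxx'$ is even for all $x,x'\in H^{2k}(X;\Z)$.
\item The map $p\circ f$ is a submersion, $N_f$ is trivial on $f^{-1}(F)$, and $\int_F[f]^2=2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $m:=1,2,1,4$ for $j=1,2,3,4$ respectively. Then
\begin{equation}\label{choice of m}
1\leq m\leq2k\qquad\text{and}\qquad\text{$j+m$ is a power of $2$.}
\end{equation}

\emph{The base.} Let $G=\langle g\rangle\cong\Z/2k$ act on an abelian variety of dimension $j$ by translation by a point of order $2k$. Let $\widetilde T$ be the blow-up of one orbit, with exceptional divisors $D_1,\ldots,D_{2k}$. For $j=1$ the blow-up is the identity and the $D_i$ are the points of the orbit. The group $G$ acts freely on $\widetilde T$. Let $\pi:\widetilde T\to T$ be the quotient, so that $T$ is an abelian variety blown up at one point. Put
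$$L:=\mathcal{O}_{\widetilde T}(D_1+\cdots+D_m),\qquad E:=\pi_*L.$$
Thus $E$ is a vector bundle of rank $2k$ on $T$, with fibres $E_t=\bigoplus_{\pi(\tilde t)=t}L_{\tilde t}$.

\emph{The total space.} Let $q:P=\PP(L\oplus\mathcal{O})\to\widetilde T$ be the projective completion of $L$, and $P_0\subset P$ its zero section. Set
$$\widetilde X:=\big\{(y_i)_{i\in\Z/2k}\in P^{2k}~\big|~q(y_i)=g^iq(y_0)\text{ for all $i$}\big\}.$$
The map $(y_i)\mapsto q(y_0)$ makes $\widetilde X$ a $(\PP^1)^{2k}$-bundle over $\widetilde T$. The shift $(y_i)\mapsto(y_{i+1})$ covers $g$, and so defines a free action of $G$ on $\widetilde X$. The quotient $X:=\widetilde X/G$ is a smooth connected projective variety. It is a bundle $p:X\to T$ whose fibre over $t$ is canonically
\begin{equation}\label{fibre}
F=\prod_{\pi(\tilde t)=t}P_{\tilde t}.
\end{equation}

\emph{Proof of (1).} A Hermitian metric on $L$ identifies $P$ with the unit sphere bundle of $L\oplus\R$. This gives real isomorphisms $T_yP_{\tilde t}\oplus\R\cong L_{\tilde t}\oplus\R$ which depend continuously on $y\in P$, where $\tilde t=q(y)$. Summing over the factors of (\ref{fibre}) we obtain an isomorphism of real vector bundles
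$$T_{X/T}\oplus p^*\pi_*\R\cong p^*E\oplus p^*\pi_*\R,$$
where $\pi_*\R$ is the direct image of the trivial real line bundle. Hence $T_{X/T}$ and $p^*E$ have the same Stiefel--Whitney classes, and so
$$c(X)\equiv p^*\big(c(T)c(E)\big)\pmod2.$$
Put $a:=p^*\big(c(T)c(E)\big)^{-1}$. This class satisfies (\ref{hypothesis}) and has no component of degree larger than $2j$. Moreover $a_j=\delta[F]$, where $\delta:=\int_T\big(c(T)c(E)\big)^{-1}$.

The integer $\delta$ can be computed in rational cohomology. Let $\epsilon$ be the class of the exceptional divisor of $T$. Then $\int_T\epsilon^j=(-1)^{j-1}$, and the blow-up formula (\cite[\S15.4]{Fu}) gives $c(T)=(1+\epsilon)(1-\epsilon)^j$. Both formulas also hold for $j=1$. We have $\pi^*E=\bigoplus_i(g^i)^*L$. The divisors $D_i$ are disjoint, and each occurs in exactly $m$ of these summands. Hence
$$\pi^*c(E)=\prod_i\big(1+[D_i]\big)^m=\pi^*(1+\epsilon)^m,$$
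so that $c(E)=(1+\epsilon)^m$ rationally, and
$$\delta=(-1)^{j-1}\langle x^j\rangle(1+x)^{-m-1}(1-x)^{-j}.$$
By (\ref{choice of m}) we have $(1+x)^{j+m}\equiv1$ modulo $2$ and $x^{j+1}$. Therefore $\delta\equiv\langle x^j\rangle(1+x)^{-1}\equiv1\pmod2$.

\emph{Proof of (2).} Choose a point $\tilde t$ over $t$. For $i\in\Z/2k$ let $\zeta_i\in H^2(F;\Z)$ be the pullback of the class of a point on the factor $P_{g^i\tilde t}$. The monomials $\zeta_I:=\prod_{i\in I}\zeta_i$, where $I$ runs over the $k$-element subsets of $\Z/2k$, form a basis of $H^{2k}(F;\Z)$. Write $x|_F=\sum_Ix_I\zeta_I$ and $x'|_F=\sum_Ix'_I\zeta_I$. Denoting complements by a bar, we have
\begin{equation}\label{pairing}
\int_Fxx'=\sum_Ix_I\,x'_{\bar I}.
\end{equation}

A path from $\tilde t$ to $g\tilde t$ projects to a loop in $T$ whose monodromy permutes the $\zeta_i$ cyclically. Classes restricted from $X$ are invariant under monodromy. So the summand in (\ref{pairing}) is constant on the orbits of $\Z/2k$ acting on subsets by translation. The stabilizer of $I$ acts freely on $I$, and so its order divides $k$. Every orbit therefore has even cardinality, and (\ref{pairing}) is even.

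\emph{Proof of (3).} The subvariety
$$\widetilde V:=\big\{(y_i)\in\widetilde X~\big|~y_i\in P_0\text{ for all even $i$}\big\}$$
is a $(\PP^1)^k$-bundle over $\widetilde T$ and is invariant under $g^2$. Put $V:=\widetilde V/\langle g^2\rangle$. Let $f$ be the embedding $V\subset\widetilde X/\langle g^2\rangle$ followed by the \'etale double cover $\widetilde X/\langle g^2\rangle\to X$. Then $f$ is an immersion and $p\circ f$ is a submersion.

The fibre $f^{-1}(F)$ has two components, namely the images of the fibres of $\widetilde V$ over $\tilde t$ and over $g\tilde t$. The map $f$ embeds them in $F\cong(\PP^1)^{2k}$ as the subvarieties on which the even, respectively the odd, coordinates vanish. Both have trivial normal bundle in $F$, and
$$[f]\big|_F=\zeta_0\zeta_2\cdots\zeta_{2k-2}+\zeta_1\zeta_3\cdots\zeta_{2k-1}.$$
The square of this class has degree $2$.
\end{proof}

The restriction $j\leq4$ is harmless because of the following observation.

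\begin{lemma}\label{runs}
Let $2\leq k<d$, and assume that $wt(i)\leq2$ for all $k+1\leq i\leq d+1$. Then either $(k,d)$ is one of $(2,4)$ and $(2,5)$, or it belongs to the second or third family in (\ref{exceptions}). In particular $d\leq k+3$.
\end{lemma}

\begin{proof}
Let $i\geq3$ satisfy $wt(i)\leq2$ and $wt(i+1)\leq2$. If $i$ is even, then $wt(i+1)=wt(i)+1$, so $i$ is a power of $2$. If $i$ is odd, then $i-1$ is a power of $2$. Applying this twice, we see that a run of three such integers must start at $3$ or at a power of $2$. Consequently a run of four must start at $3$, and there is no run of five.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
We first note that an example $(X,z)$ for $(k,d)$ gives the example $(X\times\PP^1,z\times1)$ for $(k,d+1)$, for either assertion. Indeed, by Sard's theorem finitely many smooth subvarieties or $U$-submanifolds of $X\times\PP^1$ are simultaneously transverse to some $X\times\{t\}$, and their intersections with it are of the same kind.

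Take $e\geq k$ minimal with $wt(e+1)\geq3$, so that $e\leq d$. By Lemma \ref{runs} we have $e\leq k+4$. By the previous paragraph it suffices to treat three cases.

\emph{Case 1: $d=e>k$.} Apply Proposition \ref{construction} with $j=e-k$, and put $z:=[f]\in H^{2k}_{\rm alg}(X)$. By (1) and (2), Theorem \ref{first} applies with $\Gamma=H^{2k}(X;\Z)$. By (3) the left-hand side of (\ref{congruence}) equals
$$\delta\int_Fz^2-\delta\int_{f^{-1}(F)}c_k(N_f)=2\delta.$$
Since $\delta$ is odd, $\phi(z)=1$. On the other hand, the homomorphism $\phi$ vanishes on the classes of all $U$-submanifolds. Both assertions follow.

\emph{Case 2: $e=k$ and $d=k+1$.} Apply Proposition \ref{construction} with $j=1$, and put $z:=[f]$. Suppose that an odd multiple of $z$ is a combination of classes of $U$-submanifolds, and choose a fibre $F$ transverse to all of them. We have $c(F)=\prod_i(1+2\zeta_i)\equiv1\pmod2$. By (2), Theorem \ref{first} applies to $F$ with $j=0$, $a=1$ and $\Gamma$ the image of $H^{2k}(X;\Z)$. The resulting $\phi$ vanishes on the intersections of our submanifolds with $F$. But (3) and (\ref{congruence}), applied to $f^{-1}(F)\to F$, give $\phi(z|_F)=1$. This is a contradiction.

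\emph{Case 3: $d=e=k$.} This is the theorem of Benoist and Voisin. For completeness we recover it from the same construction, again with $j=1$. Let $H$ be a sufficiently ample divisor on $X$, and $S$ a very general member of the very ample system $|F+4H|$, so that $h^{2k,0}(S)>h^{2k,0}(X)$. Under this condition the Noether--Lefschetz theorem (\cite[Ch. 3]{Vo}) says that every rational Hodge class of degree $2k$ on $S$ is restricted from $X$. By the Lefschetz hyperplane theorem the cokernel of $H^{2k}(X;\Z)\to H^{2k}(S;\Z)$ is torsion-free. So the image $\Gamma$ of this map contains $H^{2k}_{\rm alg}(S)$.

Since $[F]^2=0$, property (1) gives $c(S)\equiv(1+[F])^{-2}|_S\equiv1\pmod2$. Since $[S]\equiv[F]\pmod4$, property (2) shows that the intersection pairing on $\Gamma$ takes even values. So Theorem \ref{first} applies to $S$ with $j=0$, and $\phi$ vanishes on $H^{2k}_{\rm sm}(S)$.

By Bertini's theorem $f$ is transverse to $S$. Hence $f^{-1}(S)\to S$ is a holomorphic immersion whose normal bundle is the restriction of $N_f$ and whose class is $z:=[f]|_S$. By (3),
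$$\int_Sz^2-\int_{f^{-1}(S)}c_k(N_f)\equiv\int_F[f]^2-\int_{f^{-1}(F)}c_k(N_f)=2\pmod4.$$
Thus $\phi(z)=1$, and $(S,z)$ is the required example.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary}]
By Lemma \ref{runs}, the pairs with $2\leq k\leq d$ to which Theorem \ref{second} does not apply are among (\ref{exceptions}), $(2,4)$ and $(2,5)$. The last two are covered by Theorem \ref{negative}(1). This proves (1).

Every pair in (\ref{exceptions}) has $wt(d+1)\leq2$. For the first family $wt(n+2)=wt(k+1)\leq2$. For the other two, $n$ has the form $2^i-1$, $2^i$ or $2^i+1$, so that either $wt(n+2)\leq2$ or $n-1$ is a power of $2$. Hence the hypotheses of (2) and of (3) each exclude (\ref{exceptions}). Both statements now follow from (1), Theorem \ref{positive} and Bertini's theorem.
\end{proof}

\section{Proof of Theorem \ref{third}}\label{proof third}
We use two known facts. First, the rational Hodge classes on a very general Jacobian $A$ are the polynomials in $\theta$ (\cite[\S17.5]{BL}); in particular $A$ is simple. The class $\theta^k/k!$ is primitive in $H^{2k}(A;\Z)$, and it is algebraic by Poincar\'e's formula. So
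\begin{equation}\label{minimal class}
H^{2k}_{\rm alg}(A)=\Z\cdot\frac{\theta^k}{k!}.
\end{equation}
Second, a smooth connected subvariety $Y$ of codimension $k$ in a simple abelian variety $A$ of dimension $n$ has ample normal bundle $N$, and Sommese's Barth--Lefschetz theorem (\cite{So}; see also \cite{De}) gives
\begin{equation}\label{sommese}
\pi_i(A,Y)=0\qquad\text{for $i\leq n-2k$.}
\end{equation}

Let $Y$ be such a subvariety of our Jacobian. Since $n>4k$, it follows from (\ref{sommese}) that $H^{2i}(A;\Q)\to H^{2i}(Y;\Q)$ is an isomorphism of Hodge structures for $i\leq k$. Hence
$$c_i(N)=\beta_i\,\theta^i|_Y\qquad(\beta_i\in\Q,~1\leq i\leq k)$$
in rational cohomology. The formula $[Y]|_Y=c_k(N)$ then shows that $[Y]=\beta_k\theta^k$. Choose algebraic numbers $\rho_1,\ldots,\rho_k$ with $e_i(\rho)=\beta_i$. The polynomial expressing $l!\,ch_l$ in terms of Chern classes is the one expressing $p_l$ in terms of the $e_i$. So
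\begin{equation}\label{character}
ch(N)=k+\sum_{l\geq1}p_l(\rho)\,\frac{\theta^l}{l!}\Big|_Y.
\end{equation}

Let $1\leq l\leq k+k\lfloor\log_2k\rfloor$, so that $2l\leq n-2k$. Choose a symplectic basis of $H_1(A;\Z)$ for $\theta$. Its first $l$ pairs span a real subtorus $M\subset A$ of dimension $2l$ with $\int_M\theta^l/l!=\pm1$. By (\ref{sommese}) the inclusion of $M$ is homotopic to a map $h:M\to Y$. The torus $M$ is a complex manifold with $td(M)=1$, so (\ref{integrality}) and (\ref{character}) give
$$\pm p_l(\rho)=\int_Mch(h^*N)\,td(M)\in\Z.$$
Lemma \ref{power sums} now yields $\beta_k\in\Z$. As $H^{2k}(A;\Z)$ is torsion-free, this proves $H^{2k}_{\rm sm}(A)\subset\Z\cdot\theta^k$.

Conversely, $3\theta$ and $4\theta$ are very ample, so $3^k\theta^k$ and $4^k\theta^k$ are classes of smooth complete intersections. Hence $\theta^k\in H^{2k}_{\rm sm}(A)$. Together with (\ref{minimal class}) this proves the theorem. \qed

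\section{Remarks on the remaining pairs}\label{remarks}
Among the pairs (\ref{exceptions}), $(2,2)$ and $(2,3)$ are smoothable by Theorem \ref{positive}. We do not decide the others, the first of which are
$$(3,3),\quad(3,4),\quad(3,5),\quad(4,4),\quad(4,5),\quad(5,5),\quad(7,7).$$
For each of them $wt(e+1)\leq2$ for all $k\leq e\leq d$. The congruence on which Theorem \ref{first} rests is false in all these dimensions, as Rees and Thomas also showed.

\begin{proposition}[Rees--Thomas]
If $e\geq1$ and $wt(e+1)\leq2$, there is a smooth projective variety $V$ of dimension $e$ with $s[V]\equiv2\pmod4$.
\end{proposition}

\begin{proof}
Write $e+1=i+l$, where $i\leq l$ are powers of $2$. If $i=1$, take $V=\PP^e$ and use (\ref{valuation}). If $i\geq2$, take $V=H_{i,l}$ and use (\ref{hypersurface}).
\end{proof}

\begin{remark}
The proof of Proposition \ref{construction} uses the hypotheses on $k$ and $j$ only through (\ref{choice of m}). It therefore also works for $k=1$, provided that $j+1$ or $j+2$ is a power of $2$. In both cases $wt(k+j+1)=wt(j+2)\leq2$, so Theorem \ref{first} does not apply. This agrees with the fact that divisors are always smoothable.
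\end{remark}

\end{document}
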